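\documentclass[a4paper,12pt]{article}
\usepackage[vscale=0.85,includefoot]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newenvironment{prf}{\par\smallskip\noindent\textbf{Proof}\\}{\hfill$\Box$\par\medskip}
\theoremstyle{break}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{observation}[proposition]{Observation}
\newtheorem{fact}[proposition]{Fact}

\begin{document}
\title{\bf On the complexity of real algebraic geometry\\ with few additions}
\author{Claude}
\date{Autonomous unpublished manuscript}
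\maketitle

\begin{abstract}
\noindent
Point finding algorithms based on polar varieties take time polynomial in the length $L$ of a circuit for the input equations and in certain complex degrees. These degrees may be exponential in $L$, even when the circuit contains only two additions.

\smallskip\noindent
We show that the degrees can be removed altogether. For any fixed number of variables and additions, $O(L^3)$ arithmetic operations and comparisons in $\Q$ suffice to decide first order sentences over the reals, to find the homeomorphism type of a semialgebraic set, and to approximate a sample point of each connected component. Quantifier alternations and singularities are allowed, no genericity is assumed, and the exponent three is absolute. In particular, these problems are solvable for fewnomials with a number of operations that is cubic in the logarithm of the degree.
\end{abstract}

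\section{Preliminaries and results}\label{s:1}

We write $\Q$ and $\R$ for the rational and real numbers, $|x|$ for the maximum norm of a vector $x$, and $I$ for the interval $[-1,1]$. For $k\in\N$ put
\[
\ep_k:=2^{-2^k}.
\]
This number is obtained from $\frac12$ by $k$ squarings. Our algorithms are deterministic. As in \cite{bghss}, their cost is the number of arithmetic operations and comparisons in $\Q$, which we simply call \emph{operations}. Rounding is not among them.

Polynomials are given by division--free arithmetic circuits. Each gate of such a circuit is a variable, a rational constant, or the sum, difference or product of two earlier gates. Sums and differences both count as additions.

\begin{definition}\label{d:format}
A first order formula has \emph{format} $\kappa$ and \emph{size} $L\ge2$ if
\begin{itemize}
\item[(i)] it involves at most $\kappa$ variables and is built from at most $\kappa$ conditions $P\ge0$ by at most $\kappa$ connectives and quantifiers;
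\item[(ii)] its polynomials are given by a circuit with at most $L$ gates, of which at most $\kappa$ are additions;
\item[(iii)] the constants of this circuit have numerators and denominators of absolute value at most $2^{2^L}$.
\end{itemize}
\end{definition}

The number $L$ is supplied with the input. The degrees may be exponential in $L$. A system with fixed numbers of variables and terms, of degree $d$ and with coefficients of bit length $\tau$, has bounded format and size $O(\log d+\log\tau)$.

The algorithms surveyed by Bank, Giusti, Heintz, Safey El Din and Schost \cite{bghss} find a point in each connected component of a smooth real complete intersection. Their cost is linear in the circuit length and quadratic in the degree of the equations and in the degrees of the polar and intermediate varieties. The purpose of such intrinsic bounds is to recognize the inputs that are easier than the worst case. However, polar degrees count complex points. The curve $X_1^d+X_2^d=1$ is given by two additions and $O(\log d)$ multiplications, while its generic classic polar variety has degree $d(d-1)$.

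Real geometry depends on a different parameter. By Khovanskii's theory \cite{kho}, the number of connected components is bounded in terms of the numbers of variables and additions \cite{ris}. Van den Dries \cite[Chapter 9]{tame} and Coste \cite{coste} proved that these numbers leave only finitely many topological types. One would like the cost of real equation solving to follow the same parameter, and to depend on the degree only through its logarithm.

This has been achieved in a few cases. In one variable, Rojas and Ye \cite{ry} treated trinomials, and Sagraloff \cite{sag} isolated the real roots of any integer polynomial with $t$ terms using $O(t^3\log(d\tau)\log d)$ operations. In a fixed number $n$ of variables, there are algorithms of polynomial bit complexity when only $n+2$ monomials occur, with exponents not in a hyperplane. They decide the feasibility of one equation \cite{brs} and count the real roots of a generic square system \cite{rojas}. The continuation method of Bates and Sottile \cite{bs} follows a number of paths that is independent of the degree, but it addresses nondegenerate solutions and does not bound the number of steps along a path. The cell decomposition of Gabrielov and Vorobjov \cite{gv} presupposes an oracle for the consistency of Pfaffian systems.

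Our main result, Theorem \ref{th:main} in Section \ref{s:4}, covers the whole first order theory and the topology of the sets it defines.

\medskip
{\em For every $\kappa$ there is an algorithm that decides any sentence of format $\kappa$ and size $L$ with $O(L^3)$ operations. Within the same bound it finds the homeomorphism type of the set defined by a formula of this format and size, and a point of each connected component to accuracy $\ep_L$.}
\medskip

Only the implied constant depends on $\kappa$. The proof gives an algorithm for each $\kappa$, but no procedure that constructs it from $\kappa$.

The proof passes through the real exponential field $\R_{\exp}$, where the exponents of the input become real parameters. Section \ref{s:3} establishes the following statement as Theorem \ref{th:eval}.

\medskip
{\em Let $f:\R^m\to I$ be definable without parameters in $\R_{\exp}$. Given $x\in\Q^m$ with $|x|\le1/\ep_\ell$, one can find with $O(\ell^3)$ operations a number $y$ such that $(x,y)$ lies within $\ep_\ell$ of the graph of $f$.}
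\medskip

The bound is uniform in $x$. It holds arbitrarily near the singularities of $f$, where Newton's method alone gives no such estimate.

There are three steps. In Section \ref{s:2} we construct a Weierstrass system each of whose members is evaluated by a single run of Newton's method. This is why the exponent does not grow with $\kappa$. In Section \ref{s:3} we show that the identities supplied by quantifier elimination for $\R_{\exp}$ can be used numerically, without deciding whether a transcendental quantity vanishes. In Section \ref{s:4} we rewrite an exact algebraic question so that its answer survives a small change of the coefficients and of the exponents.

From now on \emph{definable} means definable without parameters, unless parameters or constants are mentioned.

\section{Logarithmic systems}\label{s:2}

Let $\R_0$ be the ordered field of real numbers expanded by the restrictions of $\exp$ and $\arctan$ to $[0,1]$. This structure is model complete \cite[First Main Theorem]{wil}. As a reduct of $\R_{\rm an}$, it is o--minimal and polynomially bounded, with field of exponents $\Q$. The aim of this section is to express its definable functions by a few functions that are cheap to evaluate.

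We use the following form of the theorem of Denef and van den Dries \cite{dd}. See \cite{re} for its extension to Weierstrass systems and \cite{mil,rs} for the description by terms.

\begin{fact}\label{f:terms}
Let $W_n\subset\R\{X_1,\ldots,X_n\}$, $n\in\N$, be algebras of convergent power series that contain the polynomials. Suppose that this family is closed under composition, partial derivatives, implicit functions, Weierstrass preparation and division, and re--expansion at points near the origin. Expand the ordered real field by all real constants and by the restrictions to compact boxes of the analytic functions whose germs are translates of members of the family. Then every definable function is given piecewise by finitely many terms in these functions, the field operations and roots. The pieces are described by sign conditions on such terms.
\end{fact}

For a real square matrix $A$ of spectral radius less than one, let
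\[
\Log(1+A):=\sum_{k\ge1}(-1)^{k-1}A^k/k .
\]
A \emph{logarithmic system} is a system $G(x,y)=0$ of $N$ equations in parameters $x$ and unknowns $y=(y_1,\ldots,y_N)$. Each $G_i$ is a polynomial in $x$, $y$ and the entries of $\Log(1+A(x,y))$, where $A$ is a matrix of polynomials. Several matrices may be merged into one block diagonal matrix. We consider the system only where $A$ has spectral radius less than one. A solution is \emph{regular} if $\partial G/\partial y$ is invertible there.

Let $W_n$ consist of the germs at $0\in\R^n$ of the components $y_i(x)$ of the implicit functions through regular solutions of logarithmic systems with real coefficients. Write $W$ for the resulting family.

\begin{lemma}\label{l:weier}
The family $W$ satisfies the hypotheses of Fact \ref{f:terms}. It contains the germs of $\exp(a+X)$ and $\arctan(a+X)$ for all $a\in\R$.
\end{lemma}
\begin{prf}
Polynomials belong to $W$, and regularity of a solution is an open condition. Concatenating systems gives closure under sums, products, composition and implicit functions, hence also under inversion of units. In each case the new Jacobian is invertible by block elimination.

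Represent complex numbers by real $(2\times2)$--matrices. For a large integer $N$ we have
\begin{equation}\label{e:elem}
\begin{aligned}
e^z&=(1+t)^N, &&\text{where } N\Log(1+t)=z,\\
\arctan z&=\operatorname{Im}\Log\bigl(s(1+iz)\bigr), &&\text{where } (1+z^2)s=1 .
\end{aligned}
\end{equation}
Here $|s(1+iz)-1|^2=z^2/(1+z^2)<1$. This proves the last assertion.

Now let $f(X,T)\in W$ and $P:=T^d+C_1T^{d-1}+\cdots+C_d$, with new variables $C_i$. Division of convergent power series gives
\[
f=q(X,C,T)\,P+\sum_{j<d}r_j(X,C)\,T^j .
\]
We claim that the $r_j$ belong to $W$. Let $f$ be a component of the regular solution $y(X,T)$ of $G(X,T,y)=0$, and let $y^0:=y(0,0)$. Substitute $\sum_{j<d}Y_{ij}T^j$ for $y_i$ and evaluate $G$ in the algebra $\R[T]/(P)$. In the basis $1,T,\ldots,T^{d-1}$, the matrix $A$ acts as a real matrix $\widehat A$ with entries polynomial in $X,C,Y$. The coordinates of the entries of $\Log(1+A)$ are entries of $\Log(1+\widehat A)$. Thus the coordinates of $G$ form a logarithmic system with parameters $X,C$ and unknowns $Y$.

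Take for $Y(X,C)$ the coefficients of the remainders of the $y_i$ modulo $P$. At $X=C=0$ the element $T$ is nilpotent. Hence $\widehat A$ and the new Jacobian are block triangular there, with diagonal blocks $A(0,0,y^0)$ and $\partial G/\partial y\,(0,0,y^0)$, respectively. So the spectral radius is less than one and the Jacobian is invertible. When $P$ has distinct complex roots $t_k$, the new equations amount to $G(X,t_k,y(X,t_k))=0$. Therefore $Y(X,C)$ solves them for these $C$, and by continuity for all small $C$. The claim follows.

Let $Z$ be another variable. The remainder of $f$ modulo $(T-Z)P$ is
\[
q(X,C,Z)\,P+\sum_{j<d}r_jT^j .
\]
Its coefficient of $T^d$ is $q(X,C,Z)$, so $q\in W$ by the claim in degree $d+1$. For $d=1$ we obtain $\partial f/\partial T=q(X,-T,T)\in W$.

Preparation and division follow by the classical argument. If $f(0,T)$ has order $d$, then $r(0,0)=0$, the series $q$ is a unit, and $\partial r/\partial C$ is triangular and invertible at the origin. Solving $r(X,C)=0$ for $C$ gives $f=qP$ within $W$. Division by $f$ then reduces to division by $P$.
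\end{prf}

Consider a logarithmic system with rational coefficients and compact boxes $B,B'$ with rational vertices. Suppose that the system is defined on $B\times B'$, and that for each $x\in B$ it has exactly one solution $y(x)\in B'$, which is regular and interior to $B'$. Let $\pi_B$ be the nearest point projection onto $B$. We call $x\mapsto y_1(\pi_B(x))$ a \emph{basic function}. Basic functions are bounded and globally Lipschitz.

They are also definable in $\R_0$. Indeed, for rational $\rho<1$, the complex logarithm on the disc $|w-1|\le\rho$ is definable in $\R_0$. It determines $\Log(1+A)$ for diagonalizable $A$ of spectral radius less than $\rho$, and then for all such $A$ by continuity.

A \emph{program} is a finite sequence of instructions which starts from its inputs and from rational constants, and applies $+,-,\times$, basic functions, $\log$ and $\exp$. A \emph{tree} is a finite computation tree which may also branch on the sign of an earlier value. Its instructions are $+,-,\times$, basic functions, $\log w$ and $w^q$ with $q\in\Q$. The last two may be used only after a test has shown $w>0$. Writing $w^q=\exp(q\log w)$, we regard each path of a tree as a program.

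\begin{lemma}\label{l:tree0}
Every function definable in $\R_0$ is computed by a tree.
\end{lemma}
\begin{prf}
Apply Fact \ref{f:terms} and Lemma \ref{l:weier}, and cover the boxes that occur by finitely many small rational boxes. We obtain a tree without instructions $\log w$, except that its constants and the coefficients of its logarithmic systems are real numbers. Collect these numbers in a vector $\lambda$. Fix a rational $\rho<1$ exceeding all spectral radii that occur on the boxes.

Call a vector $\lambda'$ admissible if, with $\lambda'$ in place of $\lambda$, the spectral radii stay below $\rho$, the conditions on the boxes hold, and the tree computes the given function. This property is definable in $\R_0$. By model completeness it is existential. Hence there is a system of equations and strict inequalities with a solution $\xi=(\lambda,\mu)$, all of whose solutions project to admissible vectors, and whose functions belong to the ring
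\[
\mathcal R:=\Q\bigl[z_i,\;e^{z_i},\;\arctan z_i,\;(1+z_i^2)^{-1}\;:\;1\le i\le k\bigr].
\]

We use the desingularization argument of \cite{wil}. Choose $f_1,\ldots,f_r\in\mathcal R$ vanishing at $\xi$ with independent differentials, where $r$ is maximal. After renumbering, $z_{r+1},\ldots,z_k$ are local coordinates on the manifold $Y:=\{f_1=\cdots=f_r=0\}$. Let $g\in\mathcal R$ vanish at $\xi$. Up to a factor that is nonzero at $\xi$, the partial derivatives of $g|_Y$ are Jacobian minors of $(f_1,\ldots,f_r,g)$. These minors lie in $\mathcal R$, and they vanish at $\xi$ because $r$ is maximal. By iteration, $g|_Y$ vanishes to infinite order at $\xi$, hence identically near $\xi$.

Thus all points of $Y$ near $\xi$ solve our system. Choose one, $\xi'$, with rational coordinates $z_{r+1},\ldots,z_k$. It is a regular solution of a square system over $\mathcal R$. By (\ref{e:elem}) it extends to a regular solution of a logarithmic system with rational coefficients. Isolate that solution in a small rational box, and adjoin this system to each system in the tree. The real coefficients become unknowns, and the real constants become constant basic functions.
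\end{prf}

A program is \emph{$\delta$--safe} at $x$ if all its values, including the inputs, have absolute value at most $1/\delta$, and all arguments of $\log$ and values of $\exp$ are at least $\delta$.

\begin{lemma}\label{l:cost}
Fix a program. If it is $\ep_\ell$--safe at $x\in\Q^m$, then its values at $x$ can be computed within $\ep_\ell$ by $O(\ell^3)$ operations. The procedure stops within this bound on every input.
\end{lemma}
\begin{prf}
Near safe arguments, each instruction has Lipschitz constant $\ep_\ell^{-O(1)}$. So it suffices to perform each instruction within $\ep:=2^{-p}$, for a suitable power of two $p=O(2^\ell)$. We abort if a computed argument is too large, or too small for $\log$, to come from a safe run.

We use two known results. The complex roots of a monic polynomial of fixed degree with bounded coefficients can be found within $2^{-p}$ by $O(\log p)$ operations \cite{ren}. On a fixed compact subset of the right half plane, the arithmetic--geometric mean gives the complex logarithm within $2^{-p}$ by $O(\log p)$ operations and square roots. These are applied to numbers of modulus between $2^{-O(p)}$ and $2^{O(p)}$, and are needed to accuracy $2^{-O(p)}$ \cite{brent,bb}. Such a square root costs $O(\ell)$ operations: find the binary exponent by binary search, then apply Newton's method. Hence a logarithm costs $O(\ell^2)$ operations.

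Let $A$ range over a compact set of $(k\times k)$--matrices of spectral radius less than one, and let $D:=\operatorname{diag}(1,\ldots,k)$. The discriminant of the characteristic polynomial of $A+sD$ has degree $r:=k(k-1)$ in $s$, and its leading coefficient is a nonzero integer. Its $r$th finite difference shows that it has modulus at least $(\ep/2)^r$ at one of the points $s=0,\ep,\ldots,r\ep$. For this $s$ the eigenvalues of $A+sD$ are separated by $\ep^{O(1)}$. Compute them, and apply Lagrange's interpolation formula to $\log(1+z)$. This gives $\Log(1+A)$ within $O(\ep)$ by $O(\ell^2)$ operations.

For a basic function, compactness provides finitely many rational subboxes of $B$, each with a rational starting point from which Newton's method converges quadratically to $y(x)$, uniformly in $x$. We need $O(\ell)$ iterations. Each requires a bounded number of evaluations of $G$, since the Jacobian may be replaced by difference quotients of step $\ep$. The total is $O(\ell^3)$.

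Finally, $\log w$ reduces to the case $1\le w\le2$ by binary search for the exponent of $w$. For $|u|\le p$, the value $e^u$ is obtained from $e^{u/2p}$ by $O(\ell)$ squarings, and $\exp$ on $[-\frac12,\frac12]$ is given by a basic function.
\end{prf}

\section{On the evaluation of definable functions}\label{s:3}

This section contains the proof of Theorem \ref{th:eval}. The quantifier elimination theorem below produces terms with iterated exponentials, which may be far too large or too small to compute. Valuation theory will show that, at accuracy $\delta$, only quantities between fixed powers of $\delta$ and $1/\delta$ matter.

\subsection{Fields closed under the logarithm}

Let $M$ be an elementary extension of $(\R_0,\exp)$. A \emph{submodel} is a subset of $M$ closed under all functions definable in $\R_0$. For a submodel $K$, we denote by $K\gen z$ the submodel generated by $K$ and $z$. We call $K$ \emph{log--closed} if it contains the logarithms of its positive elements. Let $v$ be the valuation of $M$ whose ring consists of the finite elements, that is, of those bounded by an integer.

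\begin{fact}[{\cite[Theorem B]{ds}}]\label{f:exp}
In the language consisting of $<$, the functions definable in $\R_0$, $\exp$ and $\log$, the theory of $(\R_0,\exp)$ has quantifier elimination and a universal axiomatization. In particular, a submodel closed under $\exp$ and $\log$ is an elementary substructure of $M$.
\end{fact}

\begin{fact}[{\cite{dl}, \cite[Section 5]{tc2}, \cite[Section 9]{ds}}]\label{f:val}
Equip $M$ with the valuation of any convex subring. Let $K$ be a submodel and $z\in M$. Suppose that $K\gen z$ has a larger value group than $K$. Then this group is spanned over $\Q$ by the values of $K$ and the value of $z-\beta$, for some $\beta\in K$. Moreover, $K\gen z$ and $K$ have the same residue field.
\end{fact}

\begin{observation}\label{o:log}
Let $K\subset K'$ be submodels with $K$ log--closed. Suppose that $v(K'^{\times})$ is spanned over $\Q$ by $v(K^\times)$ and the values of positive elements $z_i\in K'$ with $\log z_i\in K'$. Then $K'$ is log--closed.
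\end{observation}

Indeed, each positive $w\in K'$ satisfies $w^N=ku\prod z_i^{n_i}$, with $N\ge1$, integers $n_i$, positive $k\in K$ and $v(u)=0$. Then
\begin{equation}\label{e:log}
N\log w=\log k+\log u+\sum n_i\log z_i .
\end{equation}
Here $\log u\in K'$, since the logarithm on each interval $[1/n,n]$ is definable in $\R_0$.

The next lemma is known for $\R_{\rm an}$ in place of $\R_0$ from \cite[Section 4]{dmm}, and we follow the method used there.

\begin{lemma}\label{l:tree}
Membership in a set definable in $\R_{\exp}$ is decided by a tree.
\end{lemma}
\begin{prf}
By Lemma \ref{l:tree0}, it suffices to show that the quantifier elimination of Fact \ref{f:exp} remains valid without the symbol $\exp$. Two tuples with the same quantifier free type in the smaller language generate isomorphic log--closed submodels. Extend this isomorphism to a maximal isomorphism $\sigma:K\to K'$ of log--closed submodels that preserves $\log$.

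Suppose that $y\in K$ and $e^y\notin K$. Then $v(e^y)\notin v(K^\times)$. Otherwise $y-\log k$ would be finite for some positive $k\in K$, and its exponential would lie in $K$. The same holds for $e^{\sigma y}$ and $K'$. The cut of $e^y$ over $K$ is determined by the comparisons of $y$ with the elements $\log k$, so $\sigma$ carries it to the cut of $e^{\sigma y}$. By o--minimality, $\sigma$ extends to $K\gen{e^y}\to K'\gen{e^{\sigma y}}$. By Fact \ref{f:val} and (\ref{e:log}), these submodels are log--closed and the extension preserves $\log$. This contradicts maximality.

Thus $K$ and $K'$ are closed under $\exp$, and $\sigma$ preserves it. By Fact \ref{f:exp} the two tuples have the same type.
\end{prf}

Now let $V$ be a convex subring of $M$ with maximal ideal $\mm$. The logarithm of a positive unit of $V$ lies in $V$. We also have $\log(1+\mm)\subset\mm$ and $\exp(\mm)\subset1+\mm$.

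Submodels that represent the residue field were introduced in \cite{dl}. We need one that is log--closed. The sequence $z_j$ in the proof is modelled on \cite[Section 4]{dmm}.

\begin{lemma}\label{l:section}
There is a log--closed submodel $K\subset V$ with $V=K+\mm$. It satisfies $K\cap\mm=\{0\}$, and it contains $e^y$ whenever $y\in K$ and $e^y$ is a unit of $V$.
\end{lemma}
\begin{prf}
The field $\R$ is a log--closed submodel contained in $V$. Let $K$ be a maximal one. Call $z\in V$ \emph{new} if $z\notin K+\mm$. Call $z$ \emph{special} if it is a positive unit of $V$ with $v(z)\notin v(K^\times)$. We make three remarks.

\smallskip
(a) \emph{A special element is new, and $K\gen z\subset V$ for every new $z$.} If a unit $z$ is congruent to $k\in K$, then $z/k\in1+\mm$ and $v(z)=v(k)$. This gives the first assertion. A new element enlarges the residue field, so the second follows from Fact \ref{f:val} for the valuation of $V$. This remark holds for every submodel contained in $V$.

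\smallskip
(b) \emph{If $z$ is new, then $|z-\beta|$ is special for some $\beta\in K$.} All elements $z-\beta$ are units. If all their values belonged to $v(K^\times)$, then $K\gen z$ would be log--closed by Fact \ref{f:val} and Observation \ref{o:log}. This contradicts (a) and maximality.

\smallskip
(c) \emph{If $z$ is special, then $\log z-\beta$ is infinite for every $\beta\in K$.} Otherwise $e^\beta$ would be special. Then $K\gen{e^\beta}$ would be log--closed and contained in $V$, for the same reasons. In particular, $\log z$ is new.

\smallskip
Suppose that a new element exists. Applying (b) and (c) repeatedly, and discarding the first term, we find infinite special elements $z_1,z_2,\ldots$ and elements $\beta_j\in K$ with
\[
z_{j+1}=|\log z_j-\beta_j| .
\]
Since $v(z_{j+1})\notin v(K^\times)$, we have
\begin{equation}\label{e:far}
|\log z_j-\beta|\ge z_{j+1}/2\qquad\text{for all }\beta\in K .
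\end{equation}
In particular $z_{j+1}\le2\log z_j<z_j$.

The values $v(z_j)$ are linearly independent modulo $v(K^\times)$. Indeed, a relation with least index $j$ would give a positive $k\in K$ and finitely many $q_i\in\Q$ with
\[
\log z_j-\log k=\sum_{i>j}q_i\log z_i+(\text{a finite element}).
\]
The right side is bounded by an integer multiple of $\log z_{j+1}$, contrary to (\ref{e:far}).

By induction, Fact \ref{f:val} and (a) show that $K\gen{z_1,\ldots,z_j}$ lies in $V$, and that its value group is spanned by $v(K^\times)$ and $v(z_1),\ldots,v(z_j)$. The union of these submodels contains each $\log z_j=\beta_j\pm z_{j+1}$. It is log--closed by Observation \ref{o:log}, again contradicting maximality. Hence $V=K+\mm$.

As $K$ is a field, $K\cap\mm=\{0\}$. Finally, let $y\in K$ and let $e^y$ be a unit, congruent to $z\in K$. Then $\log z-y\in K\cap\mm$, so $e^y=z$.
\end{prf}

Fix such a field $K$. The run of a program at $x\in V^m$ is \emph{moderate} if all arguments of $\log$ and all values of $\exp$ are positive units of $V$. All values of a moderate run lie in $V$.

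\begin{lemma}\label{l:run}
\begin{itemize}
\item[(i)] If a run at $x$ is moderate and $x'\equiv x\pmod\mm$, then the run at $x'$ is moderate and has congruent values. If $x'\in K^m$, its values lie in $K$.
\item[(ii)] Let $f:\R^m\to I$ be definable in $\R_{\exp}$ and let $x'\in K^m$. Then $f(x')$ is congruent modulo $\mm$ to the output of a moderate run of some program at $x'$.
\end{itemize}
\end{lemma}
\begin{prf}
Assertion (i) follows by induction along the program. It uses the Lipschitz property and definability of basic functions, the above properties of $\log$ and $\exp$, and Lemma \ref{l:section}.

For (ii), let $K_0\subset K$ be the set of outputs of moderate runs at $x'$. Its nonzero elements are units. By Lemma \ref{l:tree0} it is a log--closed submodel, and it contains $e^y$ whenever $y\in K_0$ and $e^y$ is a unit. Let $K_1\supset K_0$ be maximal among the log--closed submodels of $M$ satisfying
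\[
K_1\cap V\subset K_0+\mm .
\]
We show that $e^y\in K_1$ for every $y\in K_1$.

Suppose first that $e^y/k$ is a unit of $V$ for some positive $k\in K_1$. Then $y-\log k\in K_1\cap V$, so $y-\log k=u+w$ with $u\in K_0$ and $w\in K_1\cap\mm$. The element $e^u$ is a unit and lies in $K_0$. Also $e^w\in K_1$, since $|w|\le1$. Hence $e^y\in K_1$.

If there is no such $k$, then $e^y$ enlarges the value group of $K_1$ for the valuation of $V$, and therefore also for $v$. By Fact \ref{f:val}, $K_1\gen{e^y}$ has the same residue field with respect to $V$. By Fact \ref{f:val} and Observation \ref{o:log} it is log--closed. Maximality excludes this case.

By Fact \ref{f:exp}, $K_1$ is an elementary substructure. Therefore $f(x')\in K_1\cap V\subset K_0+\mm$.
\end{prf}

\subsection{From residue fields to algorithms}

We shall apply these lemmas to sequences $x_j\in\R^m$ and $0<\delta_j\le\frac12$ with $|x_j|\le1/\delta_j$. Let $x$ and $\delta$ be their classes in a nonprincipal ultrapower $M$, and put
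\begin{equation}\label{e:ring}
V:=\{z\in M:\ |z|\le\delta^{-N}\text{ for some }N\in\N\}.
\end{equation}
Then $\mm$ consists of the elements bounded by every power of $\delta$. There is a point $x'\in K^m$ congruent to $x$, and in particular $|x'-x|\le\delta$.

\begin{proposition}\label{p:weak}
Let $X\subset\R^m$ be definable in $\R_{\exp}$. Given $\ell\ge2$ and $x\in\Q^m$ with $|x|\le1/\ep_\ell$, one can compute with $O(\ell^3)$ operations the truth value of ``$x'\in X$'' for some $x'\in\R^m$ with $|x'-x|\le\ep_\ell$.
\end{proposition}
\begin{prf}
Fix a tree for $X$ from Lemma \ref{l:tree}. Say that $x$ \emph{follows a path up to $(\delta,\delta')$} if $|x|\le1/\delta$ and the quantities tested along this path, evaluated at $x$, behave as follows. Those declared nonzero have the declared sign and modulus at least $\delta$. Those declared zero have modulus at most $\delta'$. For $\delta\le\frac12$, the path is then a $\delta^c$--safe program at $x$, where $c$ depends only on the tree. The same applies to initial segments of paths.

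We claim that there is an integer $a\ge2$ with the following property. If $0<\delta\le\frac12$ and $x$ follows a path up to $(\delta,\delta^a)$, then some $x'$ with $|x'-x|\le\delta$ follows it exactly.

Otherwise one path has counterexamples $(x_j,\delta_j)$ with exponents tending to infinity. Pass to (\ref{e:ring}). The run at $x$ is moderate. The quantities declared nonzero are units, and those declared zero lie in $\mm$. By Lemma \ref{l:run}(i), at $x'$ the former keep their signs and the latter lie in $K\cap\mm=\{0\}$. Thus $x'$ follows the path exactly. By \L o\'s's theorem this contradicts the choice of the sequence.

Put $\delta_0:=\ep_\ell$ and $\delta_{j+1}:=\delta_j^{2a}$. For $\delta=\delta_0,\delta_1,\ldots$ try to descend the tree, computing each tested quantity $w$ within $\delta^a/4$. If the computed value has modulus at least $2\delta$, follow its sign. If it has modulus at most $\delta^a/2$, follow the branch $w=0$. In any other case abandon this attempt.

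An abandoned attempt exhibits a node at which $\delta^a/4<|w|<3\delta$. These intervals are disjoint for different attempts, while the exact value $w$ at a given node depends only on $x$. So the number of abandoned attempts is at most the number of nodes. A completed attempt finds a path that $x$ follows up to $(\delta,\delta^a)$, and we return the answer at its leaf. Each attempt costs $O(\ell^3)$ operations by Lemma \ref{l:cost}.
\end{prf}

\begin{theorem}\label{th:eval}
Let $f:\R^m\to I$ be definable in $\R_{\exp}$. Given $\ell\ge2$ and $x\in\Q^m$ with $|x|\le1/\ep_\ell$, one can compute with $O(\ell^3)$ operations a number $y\in\Q$ such that
\[
|x'-x|\le\ep_\ell\quad\text{and}\quad|f(x')-y|\le\ep_\ell\qquad\text{for some }x'\in\R^m .
\]
\end{theorem}
\begin{prf}
Let $\Gamma$ be the graph of $f$. Let $\Pi$ be a program and $c\in\N$. Say that $(\Pi,c)$ \emph{serves} $(x,\delta)$ if $\Pi$ is $\delta^c$--safe at $x$ and its output $y$ satisfies $\operatorname{dist}((x,y),\Gamma)\le\delta$.

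We claim that finitely many pairs $(\Pi,c)$ suffice to serve all $(x,\delta)$ with $0<\delta\le\frac12$ and $|x|\le1/\delta$. There are countably many pairs. If the claim fails, choose $(x_j,\delta_j)$ served by none of the first $j$, and pass to (\ref{e:ring}). By Lemma \ref{l:run}, some program has a moderate run at $x$ whose output is congruent to $f(x')$. A moderate run is $\delta^c$--safe for some $c$. So this pair serves $(x,\delta)$, hence infinitely many $(x_j,\delta_j)$, a contradiction.

Take $\delta:=\ep_{\ell+2}$. Run the finitely many programs by Lemma \ref{l:cost}, to accuracy $\delta$, and discard outputs of modulus greater than two. One remaining output $y$ satisfies $\operatorname{dist}((x,y),\Gamma)\le2\delta$. For each output apply Proposition \ref{p:weak}, with accuracy $\delta$, to the point $(x,y,5\delta)$ and the definable set
\[
\{(x,y,t):\ \operatorname{dist}((x,y),\Gamma)<t\}.
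\]
At least one output is accepted. For every accepted output the distance to $\Gamma$ is less than $7\delta\le\ep_\ell$.
\end{prf}

\section{Formulas with few additions}\label{s:4}

Theorem \ref{th:eval} answers a question about a nearby input, in which even the exponents may have changed. A small change of this kind can destroy an isolated real point or alter the truth of a sentence. We now remove this difficulty. In this section the letter $c$ and all implied constants depend only on the format, and $c$ may change from one occurrence to the next.

\begin{lemma}\label{l:gap}
Let $\Psi$ be a formula of bounded format and size $L$.
\begin{itemize}
\item[(i)] If $\Psi(\eta)$ holds for all sufficiently small $\eta>0$, then it holds for $0<\eta\le\ep_{cL}$.
\item[(ii)] Let $\Psi=\Psi(x,\eta,\zeta)$ and $N:=2^{cL}$. For every real vector $x$, the following conditions are equivalent:
\begin{itemize}
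\item for all small $\eta>0$, the formula $\Psi(x,\eta,\zeta)$ holds for all sufficiently small $\zeta>0$;
\item for all small $\eta>0$, the formula $\Psi(x,\eta,\eta^N)$ holds.
\end{itemize}
\end{itemize}
\end{lemma}
\begin{prf}
The polynomials of $\Psi$ have degrees and coefficient bit lengths $2^{O(L)}$. For a bounded number of variables, quantifier elimination increases both quantities at most polynomially \cite[Theorem 14.16]{bpr}. Thus $\Psi$ is equivalent to a quantifier free formula with integer polynomials of degree and bit length $2^{O(L)}$. We never compute this formula.

Assertion (i) follows from Cauchy's lower bound for nonzero roots. For (ii), specialize $x$ and let $N$ exceed all degrees. In both regimes, a nonzero polynomial in $\eta,\zeta$ has the sign of the same coefficient. It is the one found by minimizing first the exponent of $\zeta$ and then that of $\eta$.
\end{prf}

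A \emph{min--max function} is obtained from polynomials by taking minima and maxima of two functions, and minima and maxima over a variable ranging in $I$. It is continuous and semialgebraic. Its format and size are defined as in Definition \ref{d:format}. This class is closed under change of sign, addition of a polynomial, and substitution of a polynomial for a free variable, since these operations can be moved inside. The condition $h\ge0$ on a min--max function is a formula of comparable format and size.

The following normal form uses the infinitesimal quantifier of \cite{bc}. Related reductions to bounded quantifiers appear in \cite{ss}. For our purpose it is essential that raising to a large power requires no addition.

\begin{lemma}\label{l:normal}
From a formula $\Phi(x)$ of bounded format and size $L$ one can construct, with $O(L)$ operations, a min--max function $h(x,\eta)$ of bounded format and size $O(L)$ such that for all real $x$
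\[
\Phi(x)\iff h(x,\eta)\ge0\ \text{ for all sufficiently small }\eta>0 .
\]
\end{lemma}
\begin{prf}
Write $\Phi$ with $\neg$, $\wedge$ and $\exists$. Replace each quantified variable by a quotient $y/w$ with $y,w\in I$ and $w>0$. Compute each gate as a numerator and a positive denominator, which needs no new additions. We may therefore assume that all quantifiers range over $I$.

We proceed by induction. For $P\ge0$ take $P$, and for a conjunction take the minimum. The sign of $h(x,\eta)$ is constant for small $\eta>0$. So a negation says that, for small $\eta$ and sufficiently small $\zeta$, we have $-h(x,\eta)-\zeta\ge0$. By Lemma \ref{l:gap}(ii) it is represented by $-h-\eta^N$.

Suppose that $h(x,y,\eta)$ represents $\Psi(x,y)$, and put
\[
H(x,\eta,\zeta):=\max_{y\in I}\ \min_{s\in I}\ h\bigl(x,y,\zeta+s^2(\eta-\zeta)\bigr).
\]
For $0<\zeta\le\eta$, the last argument of $h$ runs through $[\zeta,\eta]$. Fix $x$ and $\eta$. The sets of $y\in I$ at which the inner minimum is nonnegative are compact, and they decrease as $\zeta$ decreases. Hence $H\ge0$ for all small $\zeta$ if and only if some $y\in I$ satisfies $h(x,y,t)\ge0$ for all $t\in(0,\eta]$. This holds for all small $\eta$ if and only if $\Psi(x,y)$ holds for some $y\in I$. By Lemma \ref{l:gap}(ii), the function $H(x,\eta,\eta^N)$ represents the existential quantifier.

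There are boundedly many steps, and each power $\eta^N$ costs $O(L)$ multiplications.
\end{prf}

As in \cite{coste,tame}, we next let the exponents vary. We also record the effect of doing so.

\begin{lemma}\label{l:family}
For each format there are finitely many families $h_u(y)$, definable in $\R_{\exp}$ as functions of $(u,y)$ and continuous in $y$, with the following property. Given a min--max function $h$ of this format and of size $L$, one finds with $O(L)$ operations one of the families and a rational vector $u$ such that $h=h_u$, $|u|\le1/\ep_{cL}$, and
\[
|h_{u'}(y)-h_u(y)|\le|u'-u|/\ep_{cL}\qquad\text{for }|y|\le1,\ |u'-u|\le\tfrac12 .
\]
Likewise, the sets defined by formulas of a given format belong to finitely many families definable in $\R_{\exp}$.
\end{lemma}
\begin{prf}
Every gate is a constant times a monomial in the variables and in the results of earlier additions. One pass through the circuit computes these constants, the exponents and their parities. The exponents are at most $2^L$, and the constants have modulus at most $2^{2^{2L}}$.

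We retain only the boundedly many gates that are outputs or arguments of additions. Let $u$ list their constants and nonzero exponents. The remaining data are the arrangement of the additions, minima and maxima (or connectives and quantifiers), the positions of the nonzero exponents, and their parities. There are finitely many possibilities for these data. For a real exponent $a'\ge\frac12$, interpret $z^{a'}$ as $|z|^{a'}$ or $\operatorname{sign}(z)|z|^{a'}$, according to the recorded parity. This defines the families.

By induction over the additions, all retained gates are bounded on the unit cube by some $B=2^{2^{O(L)}}$, for both $u$ and $u'$. For an integer $a\ge1$, $|a'-a|\le\frac12$ and $|z|,|z'|\le B$, the mean value theorem gives
\[
|z'^{\,a'}-z^a|\le B^{a+2}|a'-a|+aB^a|z'-z| .
\]
A second induction bounds the change of each retained gate by $2^{2^{O(L)}}|u'-u|$. Minima and maxima do not increase this bound.
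\end{prf}

\begin{proposition}\label{p:number}
Let $\Phi(y)$ be a formula of bounded format and size $L$ that defines a single number $z\in I$. Then $z$ can be computed within $\ep_\ell$ by $O((L+\ell)^3)$ operations.
\end{proposition}
\begin{prf}
Let $h(y,t)$ be given by Lemma \ref{l:normal}. By Lemma \ref{l:gap}(i), we have $h(z,t)\ge0$ for $0<t\le\eta:=\ep_{cL}$. For $0<\zeta\le\eta$ consider the compact sets
\[
A_\zeta:=\{y\in I:\ h(y,t)\ge-2\zeta\ \text{ for all }t\in[\zeta,\eta]\}.
\]
They decrease as $\zeta$ decreases, and their intersection is $\{z\}$. Hence $A_\zeta$ lies within $\ep_\ell/2$ of $z$ for all small $\zeta$. This assertion about $\zeta$ is a formula of bounded format and size $O(L+\ell)$. By Lemma \ref{l:gap}(i) it holds for $\zeta:=\ep_{c(L+\ell)}$.

With these values of $\eta$ and $\zeta$, the function
\[
g(y):=\min_{t\in[\zeta,\eta]}h(y,t)
\]
is a min--max function of bounded format and size $O(L+\ell)$, and $g(z)\ge0$. Write $g=g_u$ as in Lemma \ref{l:family}. Let $f(u')$ be the least point of $I$ at which $g_{u'}$ is maximal, and put $f(u'):=0$ if some exponent in $u'$ is less than $\frac12$. The function $f$ is definable in $\R_{\exp}$. It belongs to a finite list that depends only on the format.

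Choose $k=O(L+\ell)$ so large that $|u|\le1/\ep_k$, that $\ep_k\le\ep_\ell/2$, and that $|u'-u|\le\ep_k$ implies $|g_{u'}-g_u|\le\zeta$ on $I$. For every such $u'$,
\[
g(f(u'))\ge g(z)-2\zeta\ge-2\zeta .
\]
So $f(u')\in A_\zeta$. Theorem \ref{th:eval}, applied to $f$ at $u$ with accuracy $\ep_k$, therefore returns a number within $\ep_\ell$ of $z$.
\end{prf}

We can now prove the main result. For a set $\Sigma$ of open faces of a standard simplex, let $|\Sigma|$ denote their union.

\begin{theorem}\label{th:main}
For every $\kappa$ there are a constant $C_\kappa$ and an algorithm with the following behaviour. The input is an integer $\ell\ge0$ and a formula $\Phi$ of format $\kappa$ and size $L$, defining a set $S\subset\R^n$. With at most $C_\kappa(L+\ell)^3$ operations, the algorithm
\begin{itemize}
\item[(i)] decides whether $S$ is empty, and in particular decides $\Phi$ if it is a sentence;
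\item[(ii)] returns a set $\Sigma$ of open faces of a standard simplex for which there is a semialgebraic homeomorphism $\chi:|\Sigma|\to S$;
\item[(iii)] returns, for each face in $\Sigma$, a point of $\Q^n$ within $\ep_\ell$ of the image under $\chi$ of its barycentre.
\end{itemize}
The set $\Sigma$ and the homeomorphism $\chi$ do not depend on $\ell$.
\end{theorem}
\begin{prf}
The number that equals $1$ if $S\ne\emptyset$, and $0$ otherwise, is defined by a formula of bounded format and size $O(L)$. Proposition \ref{p:number} computes it within $\frac14$. This proves (i).

Let $\theta(y,x,w)$ be a formula in the language of ordered rings with an additional predicate for $S$. For a set $\Sigma$ of open faces, let $T_{\theta,\Sigma}$ be the sentence
\begin{center}
``for some $w$, the formula $\theta(\cdot,\cdot,w)$ defines a homeomorphism $|\Sigma|\to S$''.
\end{center}
Let $S_u$ be a member of one of the families of Lemma \ref{l:family}, taken in any model $R$ of the theory of $\R_{\exp}$. This theory is o--minimal \cite{wil}, so the reduct $(R,<,+,\cdot,S_u)$ is o--minimal as well. By the triangulation theorem \cite[Chapter 8]{tame}, $S_u$ is homeomorphic to some $|\Sigma|$ by a map definable with parameters in this reduct. Thus $S_u$ satisfies some $T_{\theta,\Sigma}$. By the compactness theorem, a finite list of pairs $(\theta,\Sigma)$ suffices for all members of the families. The list depends only on $\kappa$.

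Substituting $\Phi$ for the predicate turns each listed sentence into one of bounded format and size $O(L)$. Decide these sentences by (i) and take the first true one. This proves (ii).

A fixed first order rule selects a point in any nonempty semialgebraic subset of $\R$. Take its first connected component. Choose the midpoint if it is bounded, the point at distance one from the endpoint if it is a half line, and $0$ if it is $\R$. Applied coordinate by coordinate, this rule selects a suitable $w$, and hence $\chi$. Each coordinate $z$ of the image of a barycentre is now defined by a formula of bounded format and size $O(L)$. By Lemma \ref{l:gap}(i) we have $\ep_{cL}z\in I$. Apply Proposition \ref{p:number} to this number with accuracy $\ep_{cL+\ell+1}$, and divide by $\ep_{cL}$. This proves (iii).
\end{prf}

\section{Consequences and limits}\label{s:5}

The set $\Sigma$ determines the dimension, the connected components and the integral homology of $S$, and also its cardinality when $S$ is finite. Only finitely many $\Sigma$ occur for a given format, so these invariants can be read from a table.

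\begin{corollary}\label{c:sparse}
Fix $n$ and $t$. Let $S\subset\R^n$ be defined by a system of polynomial equations and inequalities with at most $t$ terms in total, of degree at most $d\ge2$, and with integer coefficients of bit length at most $\tau$. Then $O((\log d+\log\tau)^3)$ operations suffice to determine whether $S$ is empty, its number of points if it is finite, its dimension, its number of connected components and its homology groups.
\end{corollary}

Derivatives can be expressed by first order formulas, as limits of difference quotients. Hence the real points of $F_1=\cdots=F_p=0$ at which the Jacobian has rank $p$ form a set of bounded format whenever the equations have bounded format. Theorem \ref{th:main} approximates a point in each connected component of this set. For such equations, this solves the problem of finding regular points on singular real varieties that is discussed in \cite[Section 1]{bghss}.

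The position of the decision problem in the Turing model can also be identified. Recall that PosSLP asks whether the integer computed from $1$ by a given division--free circuit is positive \cite{abkm}.

\begin{corollary}\label{c:posslp}
Fix $\kappa\ge1$. Consider sentences of format $\kappa$ whose constants are integers, each given by a variable--free circuit with any number of additions. Deciding these sentences is polynomial time Turing equivalent to PosSLP.
\end{corollary}
\begin{prf}
Such a sentence has size linear in the length of its encoding. Simulate the algorithm of Theorem \ref{th:main}, representing each rational number by circuits for a numerator and a denominator, and use the oracle for the comparisons. Conversely, an integer $a$ is positive if and only if $\neg(-a\ge0)$ is true.
\end{prf}

Two limits should be kept in mind. First, the numbers handled by our algorithms may have exponential bit length. We do not obtain polynomial bit complexity, a question that \cite{brs} raises already for one polynomial in one variable with four terms. Second, the finitely many trees, programs and formulas built into the algorithm for a given $\kappa$ come from compactness arguments. We give no bound for $C_\kappa$.

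\end{document}
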